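# Finite-time corner formation in the two-dimensional Peskin problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Peskin problem describes a closed Hookean string immersed in a planar Stokes fluid. We prove that it is not globally well-posed: there are smooth embedded strings that form a corner in finite time. The singularity is asymptotically self-similar, and we construct infinitely many profiles. Smooth data that blow up are dense, in the energy norm, among all embedded strings. The proof is not computer-assisted.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let a prime denote differentiation in the material variable. The string $X(\cdot,t):\mathbb T\to\mathbb R^2\cong\mathbb C$ moves by
$$\partial_tX(s)=\int_{\mathbb T}G\big(X(s)-X(s')\big)X''(s')\,ds',\qquad G(z)=\frac1{4\pi}\Big(-\log|z|\,\mathrm{Id}+\frac{z\otimes z}{|z|^2}\Big).\tag{1.1}$$

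### Previous results

Lin and Tong [LT] and Mori, Rodenberg and Spirn [MRS] proved local well-posedness and the stability of uniformly parametrized circles. We use the following result of [MRS]. Suppose $X_0$ belongs to the little Hölder space $h^{1,\gamma}$ and
$$|X_0|_*:=\inf_{s\ne s'}\frac{|X_0(s)-X_0(s')|}{|s-s'|}>0.$$
Then (1.1) has a unique local solution in $C_tC^{1,\gamma}\cap C^1_tC^{\gamma}$ with $|X|_*>0$, and this solution is smooth in $s$ at positive times. They also showed that a solution is global and converges to a circle unless $\|X'\|_{C^\gamma}/|X|_*$ becomes unbounded. Whether that can happen was left open.

The local and small-data theories have since reached scaling-critical spaces [GMS, CN, CS, GH, CHN]. Global solutions were constructed for two scalar reductions [GGS, T]. The strongest large-data result is due to Tong and Wei [TW]. They proved global existence whenever
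$$\Big|\arg\frac{X_0'(s)X_0'(s')}{(X_0(s)-X_0(s'))^2}\Big|<\frac\pi4\qquad\text{for all }s\neq s'.$$
To my knowledge, global regularity for general data has remained open, and no singular solution was known.

### New results

Given $\beta$ and $\vartheta$, let $V(s)=|s|^\beta e^{-i\vartheta\,\mathrm{sgn}\,s}$. This parametrizes a corner of opening $2\vartheta$. A curve is *chord-arc* if distance along it is bounded by a constant times Euclidean distance.

**Theorem 1 (self-similar profiles).** For every sufficiently large integer $n$ there are
$$\beta=n+1+o(1),\qquad \vartheta=4^{-n+O(\sqrt n)},$$
and a chord-arc curve $Y\in H^2_{\rm loc}(\mathbb R;\mathbb C)$, with $Y(0)=0$ and $Y'\neq0$, such that
$$\xi Y'-\beta Y=U,\qquad U(\xi):=\int_{\mathbb R}\big[G(Y(\xi)-Y(s))-G(Y(0)-Y(s))\big]Y''(s)\,ds.\tag{1.2}$$
Moreover $Y'=V'\,(1+O_n(|\xi|^{-1}))$ at infinity, and $\int_{R\le|\xi|\le2R}|Y''/Y'|^2\le C_n/R$ for $R\geq1$.

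**Theorem 2 (finite-time blow-up).** For each such $n$ there is a $C^\infty$ embedding $X_0:\mathbb T\to\mathbb C$ whose solution has a finite maximal existence time $T$. For some $A\in\mathbb C\setminus\{0\}$, the following hold as $t\uparrow T$.

1. $\min_s|X'(s,t)|\asymp(T-t)^{\beta-1}$, and the maximal curvature is $\gtrsim(T-t)^{-\beta}$.
2. The curves $X(t)$ are uniformly chord-arc and bounded in $C^{1,1/2}$. They converge in $C^1$ to an injective map $X_T$, with $X_T'\ne0$ for $s\neq0$ and $X_T'(s)=AV'(s)(1+o(1))$ as $s\to0$. Thus the limit is a Jordan curve with one corner, of opening $2\vartheta$.
3. $(T-t)^{-\beta}\big[X((T-t)\xi,t)-X(0,t)\big]\to AY(\xi)$ in $C^1_{\rm loc}(\mathbb R)$.

For every $p<\infty$, such data exist, with $T$ arbitrarily small, in every $W^{1,p}$-neighbourhood of every $C^1$ embedding.

In particular, the circle is a limit in the energy space $H^1$ of smooth data that blow up. We do not claim that these singularities are stable.

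### The mechanism

This paragraph is motivation only. For large $\beta$, the profile is a U with a flat bottom and two nearly vertical walls. The tension in the walls grows almost linearly with height. Many dyadic scales therefore contribute to the strain at the bottom, and the flow there is nearly linear and hyperbolic. This flow compresses the bottom and feeds it into the walls.

At leading order this works for every large $\beta$. Smoothness at the centre of the bottom imposes one more condition, which is exponentially small on the real line. We detect it on a circle in the complex plane, where it becomes $\sin\pi\beta=o(1)$.

The reduction to a linear strain is inspired by Kiselev–Šverák [KS] and Elgindi [E]. The selection of exponents by smoothness, and the truncation of a profile with finitely many unstable modes, have precedents in [MRRS]. Section 6 uses the complex form of the equation from [TW] and the semilinear structure from [MRS].

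## 2. The bottom of the profile

On $\mathcal O=\mathbb C\setminus\{x\in\mathbb R:|x|\ge1\}$ define
$$\ell(x)=\tfrac12\log(1-x^2),\qquad N(x)=\int_0^x\ell,\qquad w(x)=1+\frac{N(x)}x=1+\int_0^1\ell(ax)\,da.$$
Let $\mathbb D$ be the unit disc.

**Lemma 2.1.** There is an odd holomorphic function $x_0$ on $\mathbb D$, real on the real axis, which is $C^1$ and bi-Lipschitz on $\overline{\mathbb D}$ and satisfies
$$\xi x_0'=x_0+N(x_0),\qquad x_0(1)=1,\qquad x_0'(1)=\log2,\qquad |x_0|\le\sqrt2 .$$
It maps $\overline{\mathbb D}\setminus\{\pm1\}$ into $\mathcal O$.

*Proof.* Since $|1-a^2x^2|\ge\big|1-a|x|\big|$, we have
$$\tfrac12(1-e^{-1})\le\operatorname{Re}w(x)\le1+|x|^2/6.$$
The function $w$ extends continuously to each side of the slits, and $w(1)=\log2$. Its Taylor series gives $w\ge1-(1-\log 2)x^2\geq 1-x^2/3$ on $[0,1]$.

Put
$$\Xi(x)=x\exp\int_1^x\Big(\frac1{w(z)}-1\Big)\frac{dz}z.$$
Then $\Xi$ is odd, $\Xi(1)=1$, and $x\Xi'/\Xi=1/w$. Hence $|\Xi|$ increases strictly along rays. In particular $|\Xi|>1$ on both sides of the slits, except at $\pm1$.

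Let $x_0$ be the local inverse of $\Xi$ at $0$. Continue it along each ray $\xi=re^{i\theta}$ by solving $r\partial_rx_0=x_0w(x_0)$. On the positive axis $r^2(x_0^{-2}-\frac13)$ is nonincreasing, so $x_0'(0)^{-2}\ge\frac23$. On every ray $r^2(|x_0|^{-2}+\frac16)$ is nondecreasing, so $|x_0|^2\le2$ for $r\le1$.

Since $\Xi(x_0(\xi))=\xi$, the solution cannot reach a slit for $r\le1$ unless $\xi=\pm1$. Thus $x_0$ is holomorphic in $\mathbb D$. By the equation it is Lipschitz, and then $C^1$, on $\overline{\mathbb D}$. It is injective there and $x_0'\ne0$, so it is bi-Lipschitz. ∎

The compact set $x_0(\overline{\mathbb D})$ misses $(1,\infty)$ and has a vertical tangent at $1$. It therefore misses a small sector around $(1,\infty)$ with vertex $1$.

For $\alpha_0\in(0,\pi/2)$, let $\Sigma$ be the path that runs straight from $0$ to $\frac54e^{-i\alpha_0}$, along a circular arc to $\frac54$, and then along the real axis to $+\infty$. On its last two pieces $|1+i\sigma|^2>2$. We can thus fix $\alpha_0<\alpha_1<\pi/2$ so that
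$$1+i\sigma\notin x_0(\overline{\mathbb D})\qquad\text{for }\sigma\in\Sigma\setminus\{0\}.\tag{2.1}$$

## 3. Trial curves

Set
$$k=2n,\qquad\varepsilon=k^{-1/8},\qquad\eta=k^{-1/2},\qquad\rho=\varepsilon^{1/k},\qquad D=\{|\xi|<\rho\}.$$
We shall find $\kappa\in[k-1,k+1]$, $c>0$ and $Y=(x,y)$ such that
$$\xi Y''=\tfrac\kappa2Y'+cU'.\tag{3.1}$$
Up to a translation and a rescaling of $\xi$, this is (1.2) with $\beta=1+\kappa/2$. In Sections 3–5, constants and $o(1)$ terms are uniform as $k\to\infty$. The components $x$ and $y$ are continued to complex $\xi$ separately.

For a function on $D$, put $\|f\|=\sup_{1/2\le r<\rho}\|f(re^{i\theta})\|_{L^2(d\theta)}$. For $\xi\ge\rho$ we use
$$\zeta=k\log\xi\ge\zeta_0:=\log\varepsilon,\qquad p=\frac\rho\xi,\qquad m_0=\frac1{2-p},\qquad g_0=m_0-\frac12 .$$
Note that $dp=-p\,d\zeta/k$. Primes on functions still denote $\xi$-derivatives. Let
$$S=\{-1<\operatorname{Re}\zeta<\log(3k/2),\ |\operatorname{Im}\zeta|<\alpha_1\},$$
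which we also regard as a set of points $\xi$.

Let $[f]$ be the supremum of the $L^2(|d\zeta|)$ norms of $f$ over unit intervals of $[\zeta_0,\infty)$ and over vertical cross-sections of $S$. We write $f=O_2(h)$ if $[f/h]\lesssim1$ on the range under discussion.

Let $b(\theta)=C_0(1+|\log\theta|)$ and $\omega(\theta)=\exp(2\int_0^\theta b)$, with an absolute constant $C_0$ fixed below.

A *trial curve* is a curve $Y=(x,y)\in H^2_{\rm loc}(\mathbb R;\mathbb R^2)$, with $x$ odd and $y$ even, that has the following properties.

* **(T1)** $x$ and $y$ extend holomorphically to $D$, with $x(\rho)=x_0(\rho)$, $y(\rho)=0$ and $y'(\rho)=\varepsilon$.
* **(T2)** $|x'-x_0'|\le\varepsilon^{1/4}$ on $D$, and $\|x''\|\le\log k$.
* **(T3)** $|y|\le1/k$ and $|y'|\le\varepsilon\log k$ on $D$. Also $\|\xi y''-ky'\|\le k^{1/4}$ and $\|y''\|_{L^2(-\rho,\rho)}\le\sqrt k$.
* **(T4)** At $\xi=\rho e^{i\theta}$, we have $|x-x_0|\le\varepsilon^{1/2}\omega(\theta)$ for $0\le\theta\le\frac\pi2$, and $|y'|\le2\varepsilon\omega(\theta)$ for $0\le\theta\le\frac\pi2-k^{-1/3}$.
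* **(T5)** For $\xi\ge\rho$ we have $y'>0$ and, with $q=x'/y'$,
$$\partial_\zeta\log y'=m_0+\mu,\qquad\partial_\zeta q+2g_0q=\nu.$$
Here $\mu$ and $\nu$ extend holomorphically to $S$, with $[\mu]\le\eta$ and $[\nu/p]\le\eta$.

A trial curve is determined by $(x|_D,y|_D,\mu,\nu)$. We give the holomorphic functions the locally uniform topology, and $\mu,\nu$ on the half-line the weak $L^2_{\rm loc}$ topology. These data then form a compact, convex, metrizable set $\mathcal K$. It is nonempty: take $x=x_0$ and $y'=\varepsilon(\xi/\rho)^{k+1}$ on $D$, and $\mu=\nu=0$. Trial curves need not be embedded.

### Consequences of the definition

We have $2g_0\ge p/2$ and $\int_{\zeta_0}^\zeta p\,d\zeta=k(1-p)$. Integrating (T5) therefore gives
$$|q|\lesssim\varepsilon^{-1}e^{-k(1-p)/2}+\eta\qquad(\xi\ge\rho).\tag{3.2}$$
On $[\zeta_0,2\log k]\cup S$ we have $p=1+O(k^{-1}\log k)$. There, with $\sigma=e^\zeta/k$, the same integration gives
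$$\begin{gathered}y'=e^\zeta(1+O(\eta\log k)),\qquad x'=\log2+o(1)+O(\eta|e^\zeta|),\\ Y=(1,\sigma)+O\big(k^{-1}\log k+|\sigma|\eta\log k\big).\end{gathered}\tag{3.3}$$
For $\xi\geq\rho$ and on $S$,
$$Y''=\frac{ky'}{\xi}\big(\nu+q(\mu+1-m_0),\ m_0+\mu\big).\tag{3.4}$$

Let $L=\xi|Y'|/k$ be the length per unit of $\zeta$. These formulas, together with the Fejér–Riesz inequality for $x''$, imply the following on the real line.

* $x'+y'\gtrsim|Y'|\gtrsim1$ on $[-\rho,\infty)$. This part of the curve is therefore a Lipschitz graph over the diagonal.
* $L\asymp1/k$ on $[\zeta_0,0]$. For $\zeta\ge0$ we have $y'\asymp|Y'|$ and $y\asymp L$, and both $L$ and $|Y'|$ grow by a factor $\gtrsim e^{h/3}$ over a $\zeta$-interval of length $h$. They vary by bounded factors on unit intervals.
* $|x|\lesssim1+\eta|y|$ everywhere, and $|q|\lesssim\eta$ for $\zeta\ge\log k$.
* $Y''=O_2(kp|Y'|)$, also on $S$, and $\|Y''\|_{L^2(-1,1)}\lesssim\sqrt k$.

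For $s\ge0$ and $\xi\ge\rho$ it follows that
$$|Y(\pm s)-Y(\xi)|\gtrsim\Big|\int_\xi^s|Y'|\Big|.\tag{3.5}$$
Indeed, if $\pm s\ge-\rho$, this is the graph property. Otherwise it follows by reflection when $x(s),x(\xi)\ge0$. In the remaining case one of the two points has $y\ge1$, and the difference of the heights gives the bound.

### Complex distances

For a source $s$ and a target $\xi$, write $d=Y(s)-Y(\xi)\in\mathbb C^2$ and $d_\pm=d_1\pm id_2$. Let $\zeta'$ be the $\zeta$-coordinate of $s$, or of $-s$ if $\operatorname{Re}s<0$.

Let $\mathcal C$ be the real line with two detours. On the right, the detour is the polygon
$$\zeta':\quad0\to-i\alpha_0\to\log(5k/4)-i\alpha_0\to\log(5k/4).$$
On the left it is the image of this under $s\mapsto-\bar s$.

**Lemma 3.1.**

(a) If $\xi\in S$ and $s\in\mathbb R$, then
$$|d_\pm|\asymp|d|\asymp|Y(s)-Y(|\xi|)|+L(|\xi|)\,|\operatorname{Im}\zeta|.$$

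(b) If $\xi\in D$ and $s\in\mathcal C$, then $|d_+|\asymp|d|$. Both are comparable to $|s-\xi|$ for $s\in[-1,1]$, and to $|1\mp\xi|+|y(s)|$ on the part of $\mathcal C$ beyond $\pm1$.

(c) If $\xi\in D$, $\sigma\in\Sigma$, and $\tilde x$ is a convex combination of $x$ and $x_0$, then $\tilde x(\xi)\in\mathcal O$ and
$$|1+i\sigma-\tilde x(\xi)|\asymp|1-\xi|+|\sigma|.$$

*Proof.* The upper bounds are immediate, and conjugation exchanges $d_+$ and $d_-$. Put $Z=x+iy$, so that $d_+=Z(s)-Z(\xi)$.

(a) Suppose first that $s\geq\rho$ and $\zeta'\le2\log k$. By (3.3), $d_+$ equals
$$k^{-1}\int_\zeta^{\zeta'}(\log2+ie^z)\,dz$$
up to $o(1)$ times the claimed size. On the straight segment, the integrand has modulus $\asymp1+|e^z|$. Its argument lies in $[0,\frac\pi2+\alpha_1]$, an interval of length less than $\pi$. This gives the lower bound.

If $|s|\le\rho$, then $Z(\xi)-Z(\rho)$ and $Z(\rho)-Z(s)$ both have arguments within $o(1)$ of that same interval, so they do not cancel.

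If $s\le-\rho$, then $Z(s)=-1+iy(s)+o(1+y(s))$, whereas $|Z(\xi)-1|\le\frac32+o(1)$. Finally, if $\zeta'\ge2\log k$, then $y(s)\gtrsim k$. Both cases are immediate.

(b) By (T2) and (T3), $Z-x_0$ has Lipschitz constant $o(1)$ on $D$. This settles $|s|\le\rho$. The case $\zeta'\ge2\log k$ is again immediate. By symmetry, let $s$ lie to the right of $\rho$. Write $d_+=a_1+a_2$, where
$$\begin{aligned}a_1&=Z(s)-Z(\rho)=k^{-1}\big[(\zeta'-\zeta_0)\log2+i(e^{\zeta'}-\varepsilon)\big](1+o(1)),\\ a_2&=Z(\rho)-Z(\xi)=(x_0(\rho)-x_0(\xi))(1+o(1)).\end{aligned}$$
Up to the end of the horizontal leg of the detour, $|\arg a_1|$ is bounded by a constant less than $\pi/2$.

Suppose $|a_1|+|a_2|$ is below a small fixed constant. Then $a_2/(\rho-\xi)$ is close to $\log2$, and $\operatorname{Re}(\rho-\xi)\ge0$. Hence $|d_+|\gtrsim|a_1|+|a_2|$, which is the claimed size. Otherwise the bound follows from (2.1), (3.3) and compactness.

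(c) Repeat this argument with $a_1=1-x_0(\rho)+i\sigma$ and $a_2=\tilde x(\rho)-\tilde x(\xi)$. Also, $\tilde x$ is injective and commutes with conjugation. It is therefore real only on $(-\rho,\rho)$, where $|\tilde x|<1$. ∎

So far (T4) has not been used. By (c), we can fix $C_0$ so that
$$|\ell(\tilde x(\rho e^{i\theta}))|+2\le b(\theta)\qquad(0<\theta\le\pi/2).\tag{3.6}$$
Part (c) also gives $\|\ell(\tilde x)\|\lesssim1$, and $|\ell(\tilde x)|\lesssim\log k$ on $D$.

## 4. The velocity of a trial curve

Let $u(z)$ be the integral in (1.2) with $z$ in place of $Y(\xi)$, so that $U=u\circ Y$. It converges because $\int_R^\infty|Y''|/y\lesssim k^2/R$ for $R\ge1$.

Let $K(d)f$ be the Jacobian matrix of $z\mapsto G(z)f$ at $z=-d$. In complex notation,
$$8\pi G(z)f=(1-\log z\bar z)f+(z/\bar z)\bar f.$$
Hence $K=K_++K_-$, where the coefficients of $K_\pm$ are linear combinations of $1/d_\pm$ and $d_\mp/d_\pm^2$. Direct differentiation gives
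$$K((a,\sigma))(0,1)=\frac1{4\pi(a^2+\sigma^2)^2}\begin{pmatrix}\sigma(a^2-\sigma^2)&a(\sigma^2-a^2)\\ a(a^2+3\sigma^2)&\sigma(\sigma^2-a^2)\end{pmatrix}.\tag{4.1}$$
Put $J=\operatorname{diag}(-1,1)$.

We use the following form of the Coifman–McIntosh–Meyer theorem ([CMM]; see [HMT, §3.2] for the nontangential maximal estimate).

> **(CMM)** Let $\Gamma$ be an $M$-Lipschitz graph over a line. Let $f\in L^2(\Gamma)$ have compact support, and put $u_f=\int_\Gamma G(\cdot-z)f(z)|dz|$. On each perpendicular to the line, take the supremum of $|\nabla u_f|$ off $\Gamma$. The resulting function has $L^2$ norm at most $C_M\|f\|_{L^2}$.

Consequently the tangential derivative of $u_f$ along any $M$-Lipschitz graph over the same line obeys the same bound. To see this, apply (CMM) to almost every small translate of that graph and use the continuity of $u_f$.

**Holomorphic continuation.** Where $Y$ is analytic,
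$$[K(d)Y''(s)]Y'(\xi)=\frac{Y''(\xi)}{4\pi(s-\xi)}+O(1)\qquad(s\to\xi).$$
By Lemma 3.1(a) and Plemelj's formula, $U'$ extends holomorphically to $S$, with
$$U'=\mathcal AY'\mp\tfrac i4Y''\quad(\pm\operatorname{Im}\xi>0),\qquad\mathcal A(\xi)=\int K(d)Y''(s)\,ds.\tag{4.2}$$
For $\xi\in(-\rho,\rho)$, part (a) lets us move the $K_+$ integral to $\mathcal C$ and the $K_-$ integral to $\overline{\mathcal C}$. With these contours, part (b) shows that (4.2) also extends $U'$ holomorphically to $D$.

On $D$, split $\mathcal A=\mathcal A^{\rm in}+\mathcal A^{\rm out}$, where $\mathcal A^{\rm in}$ is the integral over $[-1,1]$. Since $|s-\xi|\gtrsim\big||s|-|\xi|\big|+|\operatorname{Im}\xi|$, Hilbert's inequality gives
$$\|\mathcal A^{\rm in}\|\lesssim\|Y''\|_{L^2(-1,1)}\lesssim\sqrt k.\tag{4.3}$$
The function $\mathcal A^{\rm in}Y'\mp\frac i4Y''$ is holomorphic in $D$. Its norm, and hence its value at $0$, is $O(k\varepsilon\log k)$. By reflection symmetry, $\mathcal A^{\rm out}(0)$ is a multiple of $J$. Therefore
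$$\mathcal A^{\rm out}(0)=\big(\gamma+O(k\varepsilon\log k)\big)J,\qquad\text{where }\gamma:=-U_1'(0)/x'(0).\tag{4.4}$$

**Lemma 4.1 (the walls).** Let $I(p)=\int_0^p(m_0^2+2m_0\mu)\,dp$. Then
$$U'=\frac{k^2}{2\pi\rho}I(p)\,JY'+O_2\big(p|Y'|\,k\log k\big),\qquad\gamma=\frac{k^2}{2\pi\rho}I(1)+O(k\log k).$$
On $S$, the first formula holds with $I(1)$ in place of $I(p)$.

*Proof.* Let the target range over a unit interval at $\zeta$, and put $\zeta_*=\max(\zeta+3,2\log k)$. We divide the sources into four groups.

*Sources with $|\zeta'-\zeta|\le3$.* The force per unit length, $Y''/|Y'|$, has root mean square $O(kp)$ on these two arcs. The right arc is a Lipschitz graph containing the target, so by (CMM) it contributes $O_2(kp|Y'|)$ to $U'$.

The same bound holds for the left arc. If $\zeta\le\log k$, that arc lies at distance $\gtrsim1\gtrsim L$. If $\zeta\ge\log k$, both arcs are Lipschitz graphs over the vertical axis, and (CMM) applies.

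*Other sources with $|s|\le\rho$.* Here $|d|\gtrsim\xi-|s|\gtrsim1/k$. By Cauchy–Schwarz they contribute $O(kp)$ to $\nabla u$.

*Other sources with $\zeta_0\le\zeta'\le\zeta_*$.* A unit interval carries total force $O(|Y'(s)|)=O(kL(s)/|s|)$. By (3.5) it lies at distance $\gtrsim L(s)+L(\xi)$. If $\zeta\le2\log k$, there are $O(\log k)$ such intervals. Otherwise their forces sum to $O(|Y'(\xi)|)$. In either case they contribute $O(kp\log k)$ to $\nabla u$.

*Sources with $\zeta'\ge\zeta_*$.* Replacing $Y(\xi)$ by $0$ costs
$$O\Big(|Y(\xi)|\int|Y''|/y^2\Big)=O(kp).$$
The sum of the integrands at $s$ and $-s$ is then an even function of $(x,x'')$. Here $x=O(\eta y)$ and, by (3.4), $x''=O_2(\eta ky'/s)$. Setting $x=x''=0$ therefore costs only $O(\eta^2k^2p)=O(kp)$. By (4.1), what remains is
$$\frac J{2\pi}\int_{s>0,\ \zeta'\ge\zeta_*}\frac{y''}y\,ds=\frac{k^2J}{2\pi\rho}\int_0^{p_*}ml\,dp,$$
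where $p_*=p(\zeta_*)$, $m=m_0+\mu$ and $l=\partial_\zeta\log y$.

We have $\partial_\zeta\log l=m-l+1/k$. Thus $f=1/l-1/m_0$ solves $\partial_\zeta f+(m+1/k)f=O_2(\eta)$, with $f(\zeta_0)=-1$. It follows that $l=m_0+O(\eta)$ for $\zeta'\ge2\log k$. Now
$$ml=m_0^2+2m_0\mu-m_0(\partial_\zeta\log l-1/k)+\mu(l-m_0).$$
The third term integrates to $O(p/k)$ by parts, and the fourth to $O(\eta^2p)$. Finally, $I(p)-I(p_*)=O(pk^{-1}\log k)$. This proves the formula on the real line.

On a cross-section of $S$, use (4.2) and Lemma 3.1(a). Hilbert's inequality replaces (CMM) for the first group, the term $\frac i4Y''$ is $O_2(k|Y'|)$, and the other groups are unchanged.

For $\gamma$, use (4.4) and estimate $\mathcal A^{\rm out}(0)$ as in the last two groups. ∎

Define
$$c=\frac\kappa{2\gamma},\qquad g=\frac{I(p)}{2I(1)},$$
with $g=\frac12$ in estimates on $S$. Since $\int_0^pm_0^2\,dp=g_0$, we have $I(1)=\frac12+O(\eta)$. Lemma 4.1 becomes
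$$ck=2\pi+O(\eta),\qquad\frac ckU'=gJY'+O_2\Big(p|Y'|\frac{\log k}k\Big).\tag{4.5}$$

**Lemma 4.2 (the bottom).** On $D$, put
$$F_1=cU_1'+\tfrac\kappa2x',\qquad F_2=cU_2'-\tfrac\kappa2y'.$$
Then $F_1$ is even, $F_1(0)=0$, $F_2$ is odd, and
$$\|F_1-\ell(x)x'\|\lesssim\varepsilon\log k,\qquad\Big\|F_2+\Big(\ell(x)\pm\frac{i\pi}{2\xi}\Big)y'\Big\|=o(\varepsilon).$$
The sign is that of $\operatorname{Im}\xi$.

*Proof.* The first assertions follow from symmetry and the choice of $c$.

For real $a\ne0$, multiply (4.1) by $2\pi$ and integrate over $0<\sigma<R$. As $R\to\infty$, the result is
$$\tfrac12\big(\log(R/|a|)-1\big)J+\tfrac\pi2\operatorname{sgn}(a)\begin{pmatrix}0&0\\1&0\end{pmatrix}+o(1).$$
Hence, for $-1<x<1$,
$$\sum_\pm\int_0^\infty\big[K((\pm1-x,\sigma))-K((\pm1,\sigma))\big](0,2\pi)\,d\sigma=-\ell(x)J.\tag{4.6}$$
Split $K=K_++K_-$ and move each integral to $\Sigma$ or $\overline\Sigma$, in accordance with $\mathcal C$ and $\overline{\mathcal C}$. By Lemma 3.1(c) and analytic continuation, (4.6) then holds with $x=x(\xi)$ for every $\xi\in D$.

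We compare (4.6) with $c(\mathcal A^{\rm out}(\xi)-\mathcal A^{\rm out}(0))$, using $\sigma=e^{\zeta'}/k$. In both, the range $|\sigma|\ge k$ contributes $O(1/k)$, because the difference of the kernels decays quadratically. On the rest of the contour, (3.3), (3.4) and (4.5) give
$$cY''\,ds=\big((0,2\pi)+O_2(\eta\log k)\big)\,d\sigma.$$
On the detours this error bound holds pointwise, by interior estimates for holomorphic functions in $S$.

Suppose $|\xi\pm1|\ge\eta$ for both signs. The pieces with $|\sigma|\le1/k$ contribute $O(1/(k\eta))=O(\eta)$. On the remainder, $d$ equals $(\pm1-x(\xi),\sigma)$ with relative error $O(\eta\log k)$, by (3.3) and (T3). Lemma 3.1 then bounds the total discrepancy by $O(\eta\log^2k)$.

If $\xi$ is within $\eta$ of $\pm1$, both expressions are $O(\log k)$. These points occupy an angle $O(\eta)$ on each circle.

Combining this with (4.3) and (4.4),
$$c\mathcal A=\big(\tfrac\kappa2-\ell(x)+O(\varepsilon\log k)\big)J+\mathcal E,\qquad\|\mathcal E\|\lesssim k^{-1/4}\log k=o(\varepsilon).$$
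Insert this in (4.2). By (T2), (T3) and (4.5), both $\|cx''\|$ and $\|\frac c4y''-\frac\pi{2\xi}y'\|$ are $o(\varepsilon)$. The diagonal error contributes $O(\varepsilon\log k)$ to $F_1$ and $O(\varepsilon^2\log^2k)$ to $F_2$. ∎

## 5. Proof of Theorem 1

We define a map $(Y,\kappa)\mapsto(\hat Y,\hat\kappa)$ of $\mathcal K\times[k-1,k+1]$ into itself.

**Step 1: the walls.** Set
$$m_0+\hat\mu=\frac\kappa{2k}+\frac ck\frac{U_2'}{y'},\qquad\hat\nu=2g_0q+\frac ck\frac{U_1'-qU_2'}{y'}.$$
These functions are holomorphic on $S$. By (4.5) and $|q|\lesssim\varepsilon^{-1}$,
$$\hat\mu=g-g_0+O_2(k^{-3/4}\log k),\qquad\hat\nu=2(g_0-g)q+O_2(pk^{-3/4}\log k).$$
On $S$ both are $o(\eta)$, because there $g-g_0=O(k^{-1}\log k)$ and $q=O(1)$.

On the real line put $M=2m_0\in[1,2]$. Then
$$g-g_0=\frac{(2-M)\int_0^pM\mu\,dp-(M-1)\int_p^1M\mu\,dp}{1+2\int_0^1M\mu\,dp}.$$
Summation over unit $\zeta$-intervals gives
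$$\Big|\int_0^pM\mu\,dp\Big|\le\eta\Big(2\log M+O\big(\tfrac pk\big)\Big),\qquad\Big|\int_p^1M\mu\,dp\Big|\le\eta\Big(2\log\tfrac2M+O\big(\tfrac1k\big)\Big).$$
Using $\log a\le a-1$,
$$\begin{aligned}2(2-M)\log M+2(M-1)\log\tfrac2M&\le2(2-M)(M-1)\big(1+\tfrac1M\big)\\&\le2\big(\tfrac14+3-2\sqrt2\big)<0.9.\end{aligned}$$
Thus $[\hat\mu]\le\eta$. The same bounds give $|g-g_0|\lesssim\eta p(1-p+1/k)$. With (3.2), this yields $[\hat\nu/p]=o(\eta)$. So (T5) is preserved.

**Step 2: the horizontal component on $D$.** Let $\hat x$ be the odd solution of $\xi\hat x''=F_1$ with $\hat x(\rho)=x_0(\rho)$. By Lemma 4.2, $\|\hat x''\|\lesssim1$, and
$$\xi(\hat x-x_0)'-(\hat x-x_0)=N(x)-N(x_0)+O(\varepsilon\log k).\tag{5.1}$$
Divide by $\xi^2$ and integrate along the circle $|\xi|=\rho$. By (3.6) and (T4),
$$|\hat x-x_0|\le\varepsilon^{1/2}\int_0^\theta b\omega+O(\varepsilon\log k)\le\varepsilon^{1/2}\omega(\theta).$$
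Now (5.1), symmetry and the maximum principle give $|\hat x'-x_0'|\lesssim\varepsilon^{1/2}\log k$ on $D$. All conditions on $x$ are preserved.

**Step 3: the vertical component on $D$.** Let
$$\psi(\xi)=\sqrt k\,\frac\xi\rho\exp\Big(-\frac k2\Big(1+\frac{\xi^2}{\rho^2}\Big)\Big).$$
For real $\lambda$, solve
$$\xi\hat y''-\kappa\hat y'=F_2+\lambda\psi,\qquad\hat y'(\rho)=\varepsilon,\quad\hat y(\rho)=0,\tag{5.2}$$
in the first quadrant of $D$. On the boundary arc,
$$\hat y'(\rho e^{i\theta})=e^{i\kappa\theta}\Big(\varepsilon+i\int_0^\theta e^{-i\kappa\theta'}(F_2+\lambda\psi)\,d\theta'\Big).\tag{5.3}$$
At $\theta=\frac\pi2-\alpha$ we have $\psi=i\sqrt k\exp(-i\alpha-k\sin^2\alpha-\frac{ik}2\sin2\alpha)$. Hence $\int|\psi|\,d\theta\lesssim1$ and $\|\psi\|\lesssim k^{1/4}$. Moreover $\psi$ is smaller than any power of $k$ for $0\le\theta\le\frac\pi2-k^{-1/3}$ and on the real diameter. Dominated convergence in the variable $\sqrt k\,\alpha$ gives
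$$i\int_0^{\pi/2}e^{i\kappa(\pi/2-\theta)}\psi\,d\theta\to-\frac{\sqrt\pi}2.\tag{5.4}$$
There is thus a unique $\lambda$ with $\operatorname{Re}\hat y'(i\rho)=0$, and we choose it.

By the equation, $\hat y'$ is then real on $(0,\rho)$ and imaginary on $(0,i\rho)$. Schwarz reflection extends it to an odd holomorphic function on $D\setminus\{0\}$. Integrating (5.2) radially inward shows that it is bounded, since $\kappa>0$. So $\hat y$ is even and holomorphic on $D$.

Lemma 4.2, (3.6) and (T4) give
$$\int_0^\theta|F_2|\,d\theta'\le\varepsilon(\omega(\theta)-1)+o(\varepsilon)\qquad(0\le\theta\le\pi/2),$$
where (T3) is used on the last arc of length $k^{-1/3}$. Hence $|\lambda|\lesssim\varepsilon$. By (5.3), $|\hat y'|\lesssim\varepsilon$ on $D$ and $\hat y'$ satisfies (T4).

It follows that $\|\xi\hat y''-k\hat y'\|\lesssim\varepsilon k^{1/4}$. Integrating $(\xi\hat y'-(\kappa+1)\hat y)'=F_2+\lambda\psi$ along the circle gives $|\hat y|\lesssim\varepsilon/k$.

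Finally, $f=(F_2+\lambda\psi)/\xi$ satisfies $\|f\|_{L^2(0,\rho)}\lesssim\varepsilon\log k$, by Fejér–Riesz. On $(0,\rho)$,
$$\frac{\hat y'(\xi)}\xi=\frac\varepsilon\rho\Big(\frac\xi\rho\Big)^{\kappa-1}-\int_\xi^\rho\Big(\frac\xi s\Big)^{\kappa-1}f(s)\frac{ds}s.$$
Since $\hat y''=\kappa\hat y'/\xi+f$, Hardy's inequality gives $\|\hat y''\|_{L^2(0,\rho)}\lesssim\varepsilon\sqrt k$. Therefore $\hat Y\in\mathcal K$.

**Step 4: the exponent.** Let $\hat\kappa$ be the point of $[k-1,k+1]$ nearest to $\kappa-(-1)^n\lambda$.

The map is continuous. Convergence in $\mathcal K$ implies convergence of $Y$ in $C^1_{\rm loc}$ and weak convergence of $Y''$ in $L^2_{\rm loc}$. The kernel in (1.2) has only logarithmic singularities, at $s=0,\pm\xi$, so it converges strongly in $L^2_{\rm loc}$. The tails are uniformly small. Thus $U$ converges pointwise. By the bounds of Section 4, $U'$ converges weakly in $L^2_{\rm loc}$ and locally uniformly on $D$ and $S$. This gives the continuity of $c$, $\lambda$ and $\hat Y$.

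The Schauder–Tychonoff theorem yields a fixed point. We claim that $\lambda=0$ there. By (5.2) and Lemma 4.2, on the quarter circle
$$\partial_\theta y'=(i\kappa+B)y'+i\lambda\psi+o_{L^1}(\varepsilon),\qquad B=-i\ell(x)+\frac\pi{2\xi}.$$
Since $\xi x_0''=\ell(x_0)x_0'$, dominated convergence gives
$$\exp\int_0^{\pi/2}B\,d\theta\to\frac{x_0'(1)}{x_0'(i)}e^{\frac\pi2(1-i)}=-i\Theta.$$
Here $\Theta>0$, because $x_0'$ is real and nonzero on both axes. Variation of constants, (5.4) and the concentration of $\psi$ near $\theta=\pi/2$ now give
$$0=\operatorname{Re}y'(i\rho)=\varepsilon\Theta\sin\frac{\pi\kappa}2-\frac{\sqrt\pi}2\lambda+o(\varepsilon).\tag{5.5}$$
If $\kappa=k\pm1$, then $\pm(-1)^n\lambda>0$, which contradicts $\hat\kappa=\kappa$. So $\kappa$ is an interior point, and this forces $\lambda=0$.

Steps 1–3 now say exactly that (3.1) holds. By (5.5), $\kappa=k+o(1)$, so $\beta=1+\kappa/2=n+1+o(1)$.

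**Step 5: embeddedness and asymptotics.** Integrating (3.1) gives
$$\xi Y'-\beta(Y-Y(0))=cU.$$
By (T2) and (3.3), $x>0$ for $\xi>0$ up to $\zeta=\log k$, and $x=1+o(1)$ at that point. Beyond it, symmetry gives $u_1(0,y)=0$, so
$$U_1=x\int_0^1\partial_1u_1(ax,y)\,da.$$
The proof of Lemma 4.1 applies to the targets $(ax,y)$, uniformly in $a\in[0,1]$. Indeed, in this range all the distance bounds follow from the heights alone, and (CMM) controls the supremum over horizontal lines. Thus
$$\partial_\zeta x=\Big(\frac\beta k-g+R_1\Big)x,\qquad\partial_\zeta y'=\Big(\frac{\beta-1}k+g+R_2\Big)y',\qquad R_j=O_2\Big(\frac{p\log k}k\Big).$$
So $x$ stays positive. Since $g=O(p)$, both $x/\xi^\beta$ and $y'/\xi^{\beta-1}$ tend to positive limits, at the rate $O_k(1/\xi)$. By (T5), $q$ converges at the same rate. By l'Hôpital's rule its limit is $\lim x/y=:\tan\vartheta>0$. The two equations also give
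$$\log\tan\vartheta=-2\int_{\zeta_0}^\infty g\,d\zeta+O(\log k)=-k\log2+O(\sqrt k).$$

Each half of the curve is a Lipschitz graph, and $x(\xi)\asymp_k\int_0^\xi|Y'|$ for $\xi>0$. Hence the whole curve is chord-arc. The bound on $Y''/Y'$ follows from (3.4). A suitable complex multiple of $Y(c\xi)-Y(0)$ has all the properties stated in Theorem 1. ∎

## 6. Proof of Theorem 2

Fix a profile. Constants may now depend on it. We put the singular time at $0$ and write $\tau=-t$ and $r=\tau+|s|$. On the circle we take $|s|\le\pi$.

### 6.1. The equation for $v=\log X'$

Put
$$\Delta=\int_s^{s+h}e^v,\qquad P=\frac{he^{v(s+h)}}\Delta,\qquad Q=\frac{he^{v(s)}}\Delta,$$
and, for $H=\pi$ or $H=\infty$,
$$\Phi=i\operatorname{Im}(P^2)+\frac{\bar P^2\bar Q}Q-\bar P\bar Q,\qquad\mathcal N_H(v)=\frac1{4\pi}\,\mathrm{p.v.}\!\int_{|h|<H}\Phi\,\frac{dh}{h^2}.$$
After an integration by parts, the velocity in (1.1) is
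$$U=\frac1{4\pi}\,\mathrm{p.v.}\!\int_{-\pi}^{\pi}\operatorname{Re}(P^2)\,\Delta\,\frac{dh}{h^2}.\tag{6.1}$$
Differentiate in $s$ with $s+h$ fixed. This gives $e^{v}/4\pi$ times the finite-part integral of $(i\operatorname{Im}P^2+\bar P^2\bar Q/Q)/h^2$. Also $PQ/h^2=-\partial_h(e^{v(s)}/\Delta)$. So $U'=e^v\mathcal N_\pi(v)$, up to boundary terms at $h=\pm\pi$.

For a closed curve these terms cancel. If $e^v$ is merely periodic and $|\Delta|\gtrsim1$ at $h=\pm\pi$, then
$$U'=e^v\mathcal N_\pi(v)+O\Big(\Big|\int_{\mathbb T}e^v\Big|\Big).\tag{6.2}$$
For the profile, truncate (1.2) at $|s|=R$ and make the same computation. The boundary terms in $U'$ are $O(1/R)$. Consequently
$$v_*(s,t)=\log\big(\tau^{\beta-1}Y'(s/\tau)\big)\qquad\text{solves}\qquad\partial_tv_*=\mathcal N_\infty(v_*).$$

Let $\Lambda=|\partial_s|$ and
$$\mathcal R_H(v)=\mathcal N_H(v)+\tfrac14\Lambda v=\frac1{4\pi}\int_{\mathbb R}\frac{\Phi\,1_{|h|<H}-(v(s+h)-v(s))}{h^2}\,dh,$$
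with the integral taken symmetrically at infinity. We have $v(s+h)-v(s)=\log(P/Q)$, and $\Phi-\log(P/Q)$ vanishes to second order at $P=Q=1$.

The integral therefore converges absolutely near $h=0$ when $v\in H^1_{\rm loc}+C^{3/4}_{\rm loc}$, by Hardy's inequality for the $H^1$ part. The identities above extend to such $v$ by mollification, in the sense of distributions.

For $0<b<\frac34$, define
$$[\phi]_{\tau,b}=\sup_{s,h}\frac{|\phi(s+h)-\phi(s)|}{|h|^{3/4}\,r^{b-3/4}}.$$

**Lemma 6.1.** Suppose that
$$|e^v|\asymp r^{\beta-1},\qquad\int_{|h|\le r/2}|v'(s+h)|^2dh\lesssim\frac1r,\qquad|\Delta|\gtrsim\Big|\int_s^{s+h}|e^v|\Big|\quad(|h|<H).\tag{6.3}$$
Then the real-linear first variation satisfies
$$|\mathcal R_H'(v)\phi|\lesssim r^{b-1}[\phi]_{\tau,b}.$$
On the circle, if $[\phi]_{\tau,b}$ is small, then also
$$|\mathcal R_\pi''(v+\phi)(\phi_1,\phi_2)|\lesssim r^{b-1}[\phi_1]_{\tau,b}[\phi_2]_{\tau,b}.$$

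*Proof.* By (6.3), $P$ and $Q$ are bounded, and $|P-1|+|Q-1|\lesssim(|h|/r)^{1/2}$ for $|h|\le r/2$.

Replacing $v$ by $v+\phi$ multiplies $P$ by $e^{\phi(s+h)}/\langle e^\phi\rangle$ and $Q$ by $e^{\phi(s)}/\langle e^\phi\rangle$, where $\langle f\rangle=\Delta^{-1}\int_s^{s+h}fe^v$. By the last condition in (6.3), each variation costs one factor of the oscillation of the perturbation between $s$ and $s+h$.

For unit seminorm, this oscillation is $O(r^b(|h|/r)^{3/4})$ if $|h|\le r/2$. It is $O(|h|^b)$ otherwise, by dyadic summation. Because of the second-order vanishing, the variations of the numerator are $O(r^b(|h|/r)^{5/4})$ in the first range. They are $O(|h|^b)$ in the second. Integration against $dh/h^2$ gives the claims. ∎

By Theorem 1, $v_*$ satisfies (6.3) uniformly in $\tau$.

### 6.2. The linear problem on the line

**Lemma 6.2.** There are $a\in(\frac14,\frac12)$ and a linear map $F\mapsto\phi$ that solves
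$$\big(\partial_t+\tfrac14\Lambda\big)\phi=\mathcal R_\infty'(v_*)\phi+F\qquad(t<0),$$
with
$$\sup_\tau\,[\phi]_{\tau,a}\lesssim\|F\|_a:=\sup\tau^{1/2-a}r^{1/2}|F|.$$

*Proof.* We work modulo functions of $t$ alone, which are recovered by integration.

Let $\mathcal P_\sigma=e^{-\sigma\Lambda/4}$ be the Poisson semigroup. If $\sigma\le\tau$ and $0\le b<1$, then $\mathcal P_\sigma r^{-b}\lesssim r^{-b}$. Thus $\mathcal P_\sigma$ is bounded for our seminorms. Moreover, if $|f|\le r^{-1/2}$ and $\frac12\le\alpha\le1$, then
$$|\mathcal P_\sigma f(s+h)-\mathcal P_\sigma f(s)|\lesssim(|h|/\sigma)^\alpha r^{-1/2}.\tag{6.4}$$
For $|h|\le r/2$ this follows from the bounds on the kernel and its derivative. For $|h|\ge r/2$ it follows from $|f|\le\sigma^{-1/2}$.

Let $\mathcal X$ be the Banach space of functions modulo constants with norm $[\cdot]_{1,1/2}$. By Lemma 6.1, (6.4) with $\alpha=\frac34$, and Duhamel's formula, the equation is well-posed in $\mathcal X$ from $\tau=1$ to $\tau=\frac12$. Let $\mathcal M$ be the homogeneous evolution over this interval, followed by the rescaling $\phi\mapsto\phi(\cdot/2)$. Let $\mathcal M_0$ be the same operator without the term $\mathcal R_\infty'(v_*)\phi$.

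We have $\mathcal M_0^j\phi=(\mathcal P_{1-2^{-j}}\phi)(2^{-j}\cdot)$, so $\|\mathcal M_0^j\|\lesssim2^{-j/2}$. By (6.4), $\mathcal M-\mathcal M_0$ maps the unit ball to functions satisfying
$$|\phi(s+h)-\phi(s)|\lesssim\min(|h|^{5/8},|h|^{7/8})\,(1+|s|)^{-1/2}.$$
These form a precompact subset of $\mathcal X$, by Arzelà–Ascoli. Hence the spectrum of $\mathcal M$ outside the disc of radius $2^{-1/2}$ is discrete. Choose $a\in(\frac14,\frac12)$ so that it misses the circle of radius $2^{-a}$.

Let $\|F\|_a\le1$. By scale invariance, the functions $\phi_j=\phi(2^{-j}\cdot,-2^{-j})$ must solve
$$\phi_{j+1}=\mathcal M\phi_j+f_j,\qquad\|f_j\|_{\mathcal X}\lesssim2^{-ja}\qquad(j\in\mathbb Z).$$
The operator $2^a\mathcal M$ has no spectrum on the unit circle. Sum its stable part over the past and its unstable part over the future. This gives a solution, linear in $F$, with $\|\phi_j\|_{\mathcal X}\lesssim2^{-ja}$. Thus $[\phi]_{\tau,1/2}\lesssim\tau^{a-1/2}$, and
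$$|\mathcal R'_\infty(v_*)\phi+F|\lesssim\tau^{a-1/2}r^{-1/2}.\tag{6.5}$$

To improve the weight, fix $(s,\tau)$ and apply Duhamel's formula starting at time $-r$. Since $a>\frac14$,
$$\frac{|\phi(s+h)-\phi(s)|}{|h|^{3/4}}\lesssim r^{a-3/4}+r^{-1/2}\int_\tau^r(\tau'-\tau)^{-3/4}\tau'^{\,a-1/2}\,d\tau'\lesssim r^{a-3/4}.\qquad∎$$

### 6.3. Closing the string

Let $X^\circ:\mathbb T\to\mathbb C$ be injective, and smooth with nonzero derivative away from $0$. Suppose that on $|s|\le5\delta<1$ it equals a nonzero complex multiple of $V$, plus a constant. We construct a singular solution that stays $C^1$-close to $X^\circ$. By the symmetries of (1.1), we may assume $X^\circ=V$ near $0$.

**An approximate solution.** Let $\chi$ be a smooth cutoff equal to $1$ on $|s|\le3\delta$ and supported in $|s|<4\delta$. For $0<\tau\le T\ll1$, put
$$v_0=\chi v_*+(1-\chi)\log(X^\circ)',$$
with matching branches. Extend $v_0$ continuously so that $e^{v_0}$ is periodic.

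By Theorem 1, $e^{v_0}=(X^\circ)'+O(\tau)$. The function $v_0$ satisfies (6.3) with $H=\pi$. For the last condition, use the profile when both points are near $0$, uniform continuity for short arcs elsewhere, and the injectivity of $X^\circ$ for the remaining pairs.

We claim that $E=\mathcal N_\pi(v_0)-\partial_tv_0$ is uniformly bounded. For $|s|\le2\delta$ it equals $\mathcal N_\pi(v_0)-\mathcal N_\infty(v_*)$. The two integrands agree for $|h|\le\delta$, and $\Phi$ is bounded. For $|s|\ge2\delta$,
$$E=\mathcal R_\pi(v_0)-\chi\mathcal R_\infty(v_*)-\tfrac14(\Lambda v_0-\chi\Lambda v_*).$$
The first two terms are bounded by (6.3) and Hardy's inequality. The singular part of the last is the commutator of $\Lambda$ with $\chi$, applied to a function bounded in $C^{1/2}$ near $s$. It is therefore bounded. The distant parts are bounded because $v_*$ is uniformly locally integrable and grows logarithmically.

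**The correction.** Let $F$ be supported in $[-\pi,\pi]\times[-T,0)$, with $\|F\|_a$ small. Let $\tilde\phi$ be given by Lemma 6.2, normalized by $\tilde\phi(0,-T)=0$. Define a periodic function $\phi$ by
$$\big(\partial_t+\tfrac14\Lambda\big)\phi=\mathcal R_\infty'(v_*)\tilde\phi+F,\qquad\phi(-T)=\chi\tilde\phi(-T)+z\chi_1\qquad(|s|\le\pi).$$
Here $\chi_1$ is a fixed smooth periodic bump near $s=\pi$ with $\int\chi_1(X^\circ)'\ne0$. The implicit function theorem gives $z\in\mathbb C$ such that
$$\int_{\mathbb T}e^{v_0+\phi}\,ds=0\qquad\text{at }t=-T.\tag{6.6}$$
This $z$ is Lipschitz in $F$, and $|z|\lesssim T+\|F\|_a$.

Put $\epsilon=\|F\|_a+|z|$. By (6.4), (6.5) and Duhamel's formula, $|\phi|\lesssim\epsilon$, and $\phi$ has $C^{3/4}$ norm $O(\epsilon)$ on $|s|\ge\delta$. The source is $O(\tau^{a-1})$ in the supremum norm, so $\phi$ converges uniformly as $t\uparrow0$.

On the line, $\phi-\tilde\phi$ solves an equation for $\partial_t+\frac14\Lambda$ whose data and source vanish on $|s|\le3\delta$. The data are $O(\epsilon(1+|s|)^a)$. The source has integral $O(\epsilon\tau^{a-1/2})$ on unit intervals. The Poisson formula therefore gives
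$$|(\phi-\tilde\phi)'|\lesssim\epsilon\qquad(|s|\le2\delta).\tag{6.7}$$
In particular $[\phi]_{\tau,a}\lesssim\epsilon$.

The function $v=v_0+\phi$ solves $\partial_tv=\mathcal N_\pi(v)$ exactly when, on $|s|\le\pi$,
$$F=E+\big[\mathcal R_\pi'(v_0)\phi-\mathcal R_\infty'(v_*)\tilde\phi\big]+\big[\mathcal R_\pi(v_0+\phi)-\mathcal R_\pi(v_0)-\mathcal R_\pi'(v_0)\phi\big].\tag{6.8}$$

The first bracket is linear in $(F,z)$. Its parts with $|s|\ge\delta$ or $|h|\ge\delta$ are $O(\epsilon)$. In the remaining part the two backgrounds coincide. There (6.7) and the proof of Lemma 6.1 give the bound $O(\epsilon(1+|\log r|))$. So the first bracket has norm $O(T^{1/2-a}\epsilon)$. Likewise $\|E\|_a\lesssim T^{1/2-a}$.

By Lemma 6.1, the second bracket has norm $O(\epsilon^2)$ and Lipschitz constant $O(\epsilon)$. For small $T$, the right side of (6.8) is thus a contraction on a ball of radius $CT^{1/2-a}$. Let $F$ be its fixed point.

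**The solution.** Integrating (6.2) over $\mathbb T$ gives
$$\Big|\frac d{dt}\int_{\mathbb T}e^v\Big|\lesssim\Big|\int_{\mathbb T}e^v\Big|.$$
By (6.6), the integral vanishes for all $t$. Choose $X(-T)$ with $X'(-T)=e^{v(-T)}$ and $X(0,-T)=X^\circ(0)$. Set
$$X(t)=X(-T)+\int_{-T}^tU\,dt',$$
with $U$ given by (6.1). Then $X'=e^v$ by (6.2), and $X$ solves the Peskin problem.

Since $\phi$ is uniformly small, $X(t)$ is uniformly chord-arc and $|X'|\asymp r^{\beta-1}$. The bounds on $v_0$ and $\phi$ show that $X$ is bounded in $C^{1,1/2}$ and that $U$ is bounded. On $[-T,0)$, the solution lies in $C_tC^{1,1/4}\cap C_t^1C^{1/4}$ and has $|X|_*>0$. By [MRS] it is the unique solution, and it is smooth for $t>-T$.

Take $X_0=X(-T/2)$ as the initial datum. Since $|X(t)|_*\to0$, the solution cannot be continued to $t=0$.

The uniform convergence of $\phi$ gives $X'\to e^{\phi(\cdot,0)}(X^\circ)'$, which proves assertion 2 with $A=e^{\phi(0,0)}$. For bounded $\xi$ and small $\tau$,
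$$\tau^{1-\beta}X'(\tau\xi,t)=e^{\phi(\tau\xi,t)}Y'(\xi),$$
which proves assertion 3. The tangent therefore turns through a fixed positive angle along an arc of length $O(\tau^\beta)$. This gives the curvature bound in assertion 1.

**Density.** The construction gives $\|X_0-X^\circ\|_{C^1}\to0$ as $T\to0$. It remains to approximate a given $C^1$ embedding by admissible curves $X^\circ$.

After a $C^1$-small change and a similarity, we may assume that the embedding is smooth and equals $s$ near $s=0$. Fix an injective curve $Z:\mathbb R\to\mathbb C$ that is smooth and regular away from $0$, equals $iV$ near $0$, and equals $s$ for $|s|\ge1$. Replace $s$ by $hZ(s/h)$ on $|s|\le h$. For small $h$ the result is an admissible $X^\circ$, and the change is $O(h^{1/p})$ in $W^{1,p}$. ∎
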